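\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,enumerate}
\usepackage[colorlinks,citecolor=magenta,linkcolor=black]{hyperref}
\usepackage[a4paper,margin=1.2in]{geometry}

\numberwithin{equation}{section}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}

\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title[Log hard Lefschetz and the Hodge standard conjecture]{Log hard Lefschetz and\\ the Hodge standard conjecture}
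\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Kato's log hard Lefschetz conjecture implies both the Hodge standard conjecture and the semisimplicity of Frobenius, for all smooth projective varieties over finite fields. More precisely, Kato's conjecture over $\overline{\FF}_p$ is equivalent to the weight--monodromy conjecture for projective strictly semistable log schemes, and both are equivalent to a form of the Hodge standard conjecture for motivated cycles. The results hold in $\ell$-adic and in crystalline cohomology. The main step turns an isotropic primitive class into a normal crossing variety without triple points on which log hard Lefschetz fails.
\end{abstract}

\maketitle

\section{Introduction}

Over the complex numbers, the hard Lefschetz theorem comes with a positivity statement, the Hodge--Riemann relations. In characteristic $p$, Deligne \cite{Deligne} proved hard Lefschetz without any analog of these relations. The expected analog is Grothendieck's \emph{Hodge standard conjecture} \cite[\S 3]{Kleiman}. It predicts that if $X$ is smooth and projective of dimension $d$, with an ample class $L$, then
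\[
  q(x) := (-1)^e \int_X L^{d-2e} x^2
\]
is positive for every nonzero primitive algebraic class $x\in H^{2e}(X)$. This is classical for divisors and open in general. See \cite{Milne} for an account of its recent solution for abelian varieties.

For degenerate varieties in characteristic $p$, hard Lefschetz itself is conjectural. Let $Y$ be a projective strictly semistable log scheme of dimension $n$, with log $\ell$-adic or log crystalline cohomology $H^*(Y)$ and weight spectral sequence $E_r^{a,b}$. Kato's \emph{log hard Lefschetz conjecture} (\cite[Conjecture~9.5]{Nakkajima}, \cite[Conjecture~2.2]{Achinger}) and the \emph{weight--monodromy conjecture} for $Y$ (\cite[\S 2.4]{Achinger}) assert, respectively, the bijectivity of the maps
\[
  L^r\colon H^{n-r}(Y)\to H^{n+r}(Y)
  \qquad\text{and}\qquad
  N^r\colon E_2^{-r,w+r}\to E_2^{r,w-r}.
\]

There are two main ways to approach these statements. If $Y$ is the special fiber of a projective family, one can use the generic fiber, as in \cite{Deligne,Scholze,NakkajimaLimits}. Otherwise, one uses positivity on the strata of $Y$, following the proof over $\CC$ \cite{SaitoMHP,GNA}. In this way Achinger \cite[Theorem~3]{Achinger}, building on \cite{RapoportZink,Ito}, proved log hard Lefschetz for $H^1$, and also in the case where the strata have algebraic cohomology and satisfy the Hodge standard conjecture. He deduced cases of Hodge symmetry for rigid spaces. The model for results of this type is the following theorem of M.~Saito.

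\setcounter{thmi}{-1}
\begin{thmi}[{\cite[Theorem~0.4]{SaitoPositivity}}] \label{thmi:saito}
  Let $Y$ be the special fiber of a projective strictly semistable scheme over the ring of integers of a $p$-adic field. If the standard conjectures hold for the strata of $Y$ and their pairwise products, then $Y$ satisfies the $\ell$-adic weight--monodromy conjecture.
\end{thmi}

In view of Deligne's theorem, one might hope to prove Kato's conjecture without proving any positivity. We show that this is impossible, and we identify exactly the statement that is needed. Fix either $\ell$-adic cohomology with $\ell\neq p$ or rational crystalline cohomology.

\begin{thmi}[Equivalent forms of Kato's conjecture] \label{thmi:equiv}
  Over $k=\overline{\FF}_p$, the following are equivalent.
  \begin{enumerate}[(a)]
    \item Log hard Lefschetz holds for all projective strictly semistable log schemes.
    \item The weight--monodromy conjecture holds for all projective strictly semistable log schemes.
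    \item For every smooth projective variety $X$ of dimension $d$, every ample $L$, and every nonzero primitive $x\in H^{2e}(X)$ such that $L^{d-2e}x$ is algebraic, one has $q(x)\neq 0$.
    \item For every $X$ and $L$, one has $q(x)\neq 0$ for every nonzero primitive class $x$ which is motivated in the sense of Andr\'e \cite{Andre}, with rational coefficients.
  \end{enumerate}
\end{thmi}

Conditions (c) and (d) are stated as non-vanishing because the numbers $q(x)$ occurring there are not known to be rational. For algebraic classes, the sign is forced.

\begin{thmi}[Log hard Lefschetz implies positivity] \label{thmi:conseq}
  Suppose that the conditions of Theorem~\ref{thmi:equiv} hold. Then:
  \begin{enumerate}[(a)]
    \item The Hodge standard conjecture holds for every smooth projective variety over $\overline{\FF}_p$.
    \item Frobenius acts semisimply on the cohomology of every smooth projective variety over a finite field of characteristic $p$.
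  \end{enumerate}
\end{thmi}

If the Lefschetz standard conjecture holds, then the classes $x$ in Theorem~\ref{thmi:equiv}(c) are algebraic. In that case Kato's conjecture is therefore equivalent to the Hodge standard conjecture as Grothendieck stated it. Assertion (b) of Theorem~\ref{thmi:conseq} is the semisimplicity conjecture of Grothendieck and Serre over finite fields. In the opposite direction, Kato, Nakayama, and Usui \cite{KNU} deduce weight--monodromy from a log Tate conjecture together with a semisimplicity hypothesis.

The implications from (c) to (a) and (b) in Theorem~\ref{thmi:equiv} refine the argument behind Theorem~\ref{thmi:saito}. The main work lies in the converse. From a counterexample $x$ to (c), we construct a log scheme without triple points for which $L\colon H^{n-1}(Y)\to H^{n+1}(Y)$ is not injective (Theorem~\ref{thm:construction}).

The construction starts with an even-dimensional quadric and the difference $\delta$ of its two rulings. This class dies in the ambient projective space. By attaching blown-up $\PP^1$-bundles to that projective space, we can modify the quadric in many ways while keeping $\delta$ homologous to zero. We do so until the modified quadric contains a subvariety $C$ mapping to $X$, on which $\delta$ represents the cycle $z=L^{d-2e}x$. The cone over $C$ then carries a nonzero class $\zeta$, built from $x$, such that $L\zeta$ is homologous to a multiple of $\delta$ up to a boundary term. Doubling removes the boundary term. The equation $xz=0$ is what makes $\zeta$ a cocycle.

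We do not prove any of the four equivalent conjectures. Moreover, the log schemes we construct are not given as special fibers. Our results therefore do not show that Deligne's conjecture over $p$-adic fields, or log hard Lefschetz for special fibers of formal schemes, implies a standard conjecture. It would be interesting to know whether they do.

In \S\ref{s:chains} we describe a type of class whose existence contradicts both log conjectures. In \S\ref{s:caps} we develop the gluing operations, and in \S\ref{s:construction} we use them to produce such a class from $x$. In \S\ref{s:converse} we derive the consequences of condition (c) and finish the proofs.

\section{Chains and the weight spectral sequence}
\label{s:chains}

Until the end of \S\ref{s:construction}, $k$ may be any algebraically closed field of characteristic $p>0$.

\subsection{Conventions}

We write $H^*$ for the chosen cohomology theory and $F$ for its coefficient field, and we trivialize Tate twists. Hard Lefschetz holds for smooth projective varieties \cite{Deligne,KatzMessing}. Varieties are connected, and algebraic classes have rational coefficients. Line bundles are written additively and share their names with their Chern classes. We usually omit pullbacks from the notation. If $S'\subseteq S$ are smooth and projective, then $\cN_{S'/S}$ is the normal bundle, and $S'_*v\in H^*(S)$ is the Gysin image of $v\in H^*(S')$.

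Let $D\subseteq S$ be a smooth divisor and let $b$ be the blow-up of $S$ along a smooth $\Sigma\subsetneq D$, with exceptional divisor $E$. The total transform of $D$ is $\tilde D+E$, and correspondingly
\begin{equation} \label{eqn:blowup}
  b^*D_*v = \tilde D_*v + E_*(v|_\Sigma) \qquad\text{for } v\in H^*(D).
\end{equation}

\begin{lemma}[Weak Lefschetz] \label{lemma:WL}
  Let $S'\subseteq S$ be smooth projective schemes of pure dimension such that $S\setminus S'$ is a union of $s$ affine open subsets. For $i<\dim S-s$, the restriction $H^i(S)\to H^i(S')$ is bijective, and so is the dual Gysin map
  \[
    H^{2\dim S'-i}(S')\to H^{2\dim S-i}(S).
  \]
  In particular, if $B\subseteq S$ is a smooth ample divisor and $v\in H^{\dim S}(S)$ satisfies $B\cdot v=0$, then $v|_B=0$.
\end{lemma}

\begin{proof}
A smooth affine variety has no cohomology above its dimension. By Mayer--Vietoris and duality, $H^i_c(S\setminus S')=0$ for $i\leq \dim S-s$. In the crystalline case, use rigid cohomology \cite{Berthelot}.
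\end{proof}

\subsection{Chains}

Let $Y$ be a projective strictly semistable log scheme over $k$, and let $Y^{(r)}$ be the disjoint union of the $r$-fold intersections of its components. We use the weight spectral sequence \cite{RapoportZink,Mokrane,Nakayama,Nakkajima} in the notation of \cite[\S 2.4]{Achinger}:
\[
  E_1^{a,b}=\bigoplus_{i\geq\max(a,0)}H^{2(a-i)+b}(Y^{(2i-a+1)})\quad\Rightarrow\quad H^{a+b}(Y).
\]
Its differential is $d_1=\rho+\tau$, where $\rho$ and $\tau$ are the alternating sums of the restriction maps and of the Gysin maps, and it degenerates at $E_2$. The operator $N\colon E_1^{a,b}\to E_1^{a+2,b-2}$ is the identity on the summands common to source and target, and zero on the others. An ample class $L$ acts by cup product on the strata.

\begin{defin}
  A \emph{chain} is a projective scheme $Y=Y_0\cup\dots\cup Y_r$ glued from smooth $n$-dimensional varieties $Y_i$ along pairwise disjoint smooth divisors $D_i=Y_{i-1}\cap Y_i$, such that the two normal bundles of each $D_i$ are inverse to each other.
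\end{defin}

The condition on normal bundles is Friedman's $d$-semistability \cite{Friedman}. It implies that $Y$ underlies a strictly semistable log scheme \cite[Theorem~11.7]{FKato}. To check projectivity, it suffices to find ample $\QQ$-line bundles on the $Y_i$ which agree on the $D_i$.

The $E_1$-page of a chain consists of the complexes
\[
  H^{b-2}(Y^{(2)})\xrightarrow{\ \tau\ }H^b(Y^{(1)})\xrightarrow{\ \rho\ }H^b(Y^{(2)}).
\]
We write $u\sim u'$ if $u-u'\in\im\tau$. Thus the Gysin images of a class on $D_i$ in the two adjacent components are equivalent.

\subsection{Null classes}

From now on, all chains have odd dimension $n=2j+1\geq 3$.

\begin{defin} \label{def:null}
  Let $Y$ be a chain with an ample class $L$. A \emph{null class} is an element $\zeta=(\zeta_i)\in H^{n-1}(Y^{(1)})$ such that
  \begin{enumerate}[(a)]
    \item $\rho\zeta=0$ and $L\zeta\sim 0$,
    \item for some $a$, the class $\zeta_a$ is not a sum of Gysin images of classes on the divisors $D_i\subseteq Y_a$.
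  \end{enumerate}
\end{defin}

\begin{lemma} \label{lemma:null-HL}
  If $(Y,L)$ has a null class and $\rho\colon H^n(Y^{(1)})\to H^n(Y^{(2)})$ is surjective, then $L\colon H^{n-1}(Y)\to H^{n+1}(Y)$ is not injective.
\end{lemma}

\begin{proof}
A null class defines a nonzero element of $E_\infty^{0,n-1}$. Lift it to the corresponding step of the filtration on $H^{n-1}(Y)$. The product of the lift with $L$ has zero image in $E_\infty^{0,n+1}$, so it lies in $E_\infty^{1,n}=0$.
\end{proof}

\begin{lemma} \label{lemma:null-WM}
  If $(Y,L)$ has a null class, then the weight--monodromy conjecture fails for some projective strictly semistable log scheme over $k$.
\end{lemma}

\begin{proof}
We may assume that the conjecture holds for $Y$, so that $H^{n-1}(Y^{(2)})=\ker\tau\oplus\im\rho$. Let $\zeta$ be a null class. Write $L\zeta=\tau(v_0+Lv_1)$ with $Lv_0=0$, and replace $\zeta$ by the null class $\zeta-\tau v_1$. Since $v_0\in\ker\tau+\im\rho$, we find $\zeta'\in H^{n-1}(Y^{(1)})$ with
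\[
  \tau\rho\zeta'=L\zeta, \qquad L^2\zeta=0.
\]
Hard Lefschetz on $Y^{(1)}$ gives $L\zeta\neq 0$, hence $\rho\zeta'\neq 0$.

The product $Y\times Y$ over the log point has local models $x_1y_1=x_2y_2=t$, where $x_1$ and $x_2$ are the equations of the components of even index. Its log blow-up along $(x_1,x_2)$ has charts of the form $(x_1/x_2)\,x_2\,y_1=t$, so it is strictly semistable and projective. In this modification, each $Y_a\times Y_b$ with $a\equiv b \pmod 2$ is blown up along the loci $D_i\times D_{i'}$ which it contains, and the other components are unchanged. The two exceptional divisors over $D_i\times D_{i'}$ are glued to each other. Let $W$ be the preimage of a general member of a large multiple of $L\boxtimes L$ on $Y\times Y$. It is strictly semistable of dimension $2n-1$, and $W^{(4)}=\emptyset$.

Pull back $\omega=\zeta\otimes\zeta'-\zeta'\otimes\zeta$ to $H^{2n-2}(W^{(1)})$. We claim that $\tau\rho\,\omega$ is the pullback of
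\begin{equation} \label{eqn:omega}
  (\tau\rho\otimes 1+1\otimes\tau\rho)\,\omega=\zeta\otimes L\zeta-L\zeta\otimes\zeta.
\end{equation}
Up to an overall sign, the value of $\tau\rho\,\omega$ on a component $W_\alpha$ is $\sum_{\beta\neq\alpha}(W_\alpha\cap W_\beta)_*(\omega_\alpha-\omega_\beta)$. This proves the claim on the components which were not blown up. Now consider a blown-up component and one of its exceptional divisors $E$. Let $\omega_0,\dots,\omega_3$ be the restrictions to the center of the classes on this component, on its two neighbors, and on the opposite component. By \eqref{eqn:blowup}, the discrepancy along $E$ is $E_*$ applied to
\[
  (\omega_0-\omega_3)-(\omega_0-\omega_1)-(\omega_0-\omega_2)=\pm(\rho\otimes\rho)\,\omega=0.
\]
The claim follows. The class \eqref{eqn:omega} has middle degree and is killed by $L\otimes1+1\otimes L$. Hence $\tau\rho\,\omega=0$ by Lemma~\ref{lemma:WL}.

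Thus $\rho\omega$ is a cocycle in $E_1^{-1,2n}(W)=H^{2n-2}(W^{(2)})$, and $N(\rho\omega)=d_1\omega$ is a coboundary. It remains to show that $\rho\omega\notin\tau H^{2n-4}(W^{(3)})$. Take $a$ as in Definition~\ref{def:null}(b), and take $b$ such that the component $v$ of $\rho\zeta'$ on $D_b$ is nonzero. On the double locus which is the hyperplane section of $Y_a\times D_b$, the class $\rho\omega$ equals $\pm\zeta_a\otimes v$. The triple loci contained in it are the hyperplane sections of the varieties $D_i\times D_b$ with $D_i\subseteq Y_a$. Their classes of degree $2n-4$ extend to $D_i\times D_b$ by Lemma~\ref{lemma:WL}. Also, $H^{2n-2}(Y_a\times D_b)$ injects into the cohomology of the hyperplane section. So if $\rho\omega\in\im\tau$, then $\zeta_a\otimes v$ is a sum of Gysin images from the $D_i\times D_b$. By the K\"unneth formula, this contradicts the choice of $a$.
\end{proof}

\section{Caps}
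\label{s:caps}

\begin{defin}
  A \emph{cap} is a triple $(P,D,\delta)$ of the following kind. The scheme $P=P_0\cup\dots\cup P_r$ is a chain in which each $P_{i-1}\cap P_i$ has anti-ample normal bundle in $P_i$. The \emph{boundary} $D\subseteq P_r$ is a smooth connected divisor disjoint from $P_{r-1}$. Finally, $\delta\in H^{2j}(D)$ satisfies $D_*\delta\sim 0$.

  We always write $\eta$ for the normal bundle of $D$. An element $\lambda\in\Pic(D)\otimes\QQ$ is \emph{admissible} if it is the restriction of an ample $\QQ$-line bundle on $P$.
\end{defin}

\begin{example} \label{ex:quadric}
Let $Q\subseteq\PP^{2j+1}$ be a smooth quadric with hyperplane class $h$. Let $\delta$ be the difference of the classes of two $j$-planes in different rulings. Then $(\PP^{2j+1},Q,\delta)$ is a cap with $\eta=2h$. We have $h\delta=0$, and $\delta$ has degree $\pm1$ on every $j$-plane in $Q$.
\end{example}

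\subsection{Two operations} \label{ss:operations}

Let $(P,D,\delta)$ be a cap and let $\lambda$ be admissible.

\emph{Blowing up.} Let $\Sigma\subsetneq D$ be smooth and closed, with $\delta|_\Sigma=0$. Blow up $P$ along $\Sigma$, replace $D$ by its strict transform, and pull back $\delta$. By \eqref{eqn:blowup}, the result is a cap. If $E$ is the exceptional divisor, then the new normal bundle is $\eta-E$, the class $\lambda-\varepsilon E$ is admissible for small $\varepsilon>0$, and $E\delta=0$.

\emph{Attaching a cone.} Suppose that $\eta$ is ample and $\eta\delta=0$. Let $\pi\colon R\to D$ be the total space of $\eta$ compactified by a section at infinity $D_0$. The normal bundle of $D_0$ is $-\eta$, and the zero section has class
\[
  \theta=D_0+\pi^*\eta.
\]
The class $\pi^*\lambda+\theta$ is ample and restricts to $\lambda$ on $D_0$. Identifying $D_0$ with $D$ therefore gives a chain $P\cup R$.

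Choose $m\geq1$ such that $m\eta$ is very ample and $(m-1)\eta$ is globally generated. Then $|m\theta|$ embeds $R\setminus D_0$. A general $D'\in|m\theta|$ is smooth, connected, disjoint from $D_0$, and finite flat of degree $m$ over $D$. Since
\begin{equation} \label{eqn:flow}
  D'_*\delta=m\theta\cdot\pi^*\delta=m\,D_{0*}\delta\sim 0,
\end{equation}
the triple $(P\cup R,D',\delta)$ is a cap. Its normal bundle is $m\eta$, and $\lambda+\eta$ is admissible. We say that it is obtained by \emph{attaching a cone of degree $m$}. If $\mu$ is very ample on $D$ and $\mu-\eta$ is globally generated, then $\mu$ is very ample on $D'$. This applies to $m\eta$, and to $\eta$ if $\eta$ is very ample.

Suppose that finitely many smooth locally closed subvarieties of $D$ are given. By Bertini's theorem, their preimages in $D'$ are smooth, with the pulled back normal bundles, and those of positive dimension remain irreducible. Whenever we attach a cone, we replace the subvarieties under consideration by their preimages and keep their names. For closed subvarieties, pullback to the preimage is injective on cohomology and commutes with Gysin maps.

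Combining the two operations, we can adjust the polarization of a cap and the normal bundles of its subvarieties.

\begin{lemma} \label{lemma:normalize}
  Suppose that $\eta$ is ample and that $\eta\delta=\lambda\delta=0$. By attaching a cone and blowing up a divisor in the boundary, one obtains a cap whose normal bundle is admissible and is a positive multiple of $\lambda+\eta$.
\end{lemma}

\begin{proof}
Let $\mu$ be a positive integral multiple of $\lambda+\eta$. Attach a cone of degree $m\gg0$, and let $L$ be an ample $\QQ$-line bundle on the new chain restricting to $\mu$ on $D'$. Choose a smooth $B\in|m\eta-\mu|$ on $D'$. Lemma~\ref{lemma:WL} gives $\delta|_B=0$, so we may blow up $B$. The new boundary $\tilde D\simeq D'$ has normal bundle $\mu$. It is relatively ample for the blow-up, so $L+\varepsilon\tilde D$ is ample for small $\varepsilon>0$. This class restricts to $(1+\varepsilon)\mu$.
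\end{proof}

We say that $\eta$ \emph{cuts out} a closed subvariety $S\subseteq D$ if $I_S\otimes\eta$ is globally generated.

\begin{lemma} \label{lemma:twist}
  Suppose that $\eta$ is very ample, that $\eta\delta=0$, and that $\eta$ cuts out a smooth subvariety $T\subsetneq D$. Let $t\geq1$. Attach a cone of degree $t+1$, and then blow up $T\cap B$ for a general $B\in|t\eta|$. The result is a cap with the following properties.
  \begin{enumerate}[(a)]
    \item The strict transform of $T$ is isomorphic to $T$, and its normal bundle is $\cN_{T/D}(-t\eta)$.
    \item The new normal bundle $\eta'$ is very ample, $\eta'\delta=0$, and $\eta'|_T=\eta|_T$.
    \item If $\eta$ cuts out $S\subseteq T$, then $\eta'$ cuts out the copy of $S$ in the strict transform of $T$.
    \item If some admissible class restricts to a multiple of $\eta$ on $T$, then the same holds for the new cap.
  \end{enumerate}
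\end{lemma}

\begin{proof}
We have $\delta|_B=0$ by Lemma~\ref{lemma:WL}, so the result is a cap. The center is a Cartier divisor of class $t\eta$ on $T$. This gives (a), and shows that $E$ restricts to $t\eta$ on the strict transform $\tilde T$, which gives (d).

The sections of $I_T(t\eta)$ generate $I_{\tilde T}(t\eta-E)$. The equation of $B$ defines a section $s$ of $t\eta-E$ which vanishes nowhere on $\tilde T$. Thus $t\eta-E$ is globally generated, and it is relatively very ample. As $\eta'=\eta+(t\eta-E)$, we get (b). For (c), the sheaf $I_{\tilde T}\otimes\eta'$ is globally generated, and the products of $s$ with the sections of $I_S\otimes\eta$ define $S$ inside $\tilde T$.
\end{proof}

\subsection{From caps to null classes}

\begin{prop} \label{prop:criterion}
  Let $(P,D,\delta)$ be a cap with $\eta$ very ample and $\eta\delta=0$. Let $C\subseteq T\subsetneq D$ be smooth closed subvarieties such that $\eta$ cuts out $C$ and some admissible class $\lambda$ restricts to a multiple of $\eta$ on $T$. Put $\cN=\cN_{C/D}$ and let $c$ be its rank. Suppose that there are $m\geq2$ and $a\in H^{2j-2c}(C)$ such that
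  \begin{enumerate}[(a)]
    \item $c_c(\cN(-m\eta))\cdot a=\delta|_C\neq0$,
    \item the Gysin image of $a$ in $H^*(T)$ is divisible by $\eta$.
  \end{enumerate}
  Then there is a chain which has a null class and for which $\rho$ is surjective in degree $n$.
\end{prop}

\begin{proof}
Attach a cone $R$ of degree $m$, with $D'$ transversal to $\Xi=\pi^{-1}(C)$. In this proof $C$ and $T$ continue to denote subvarieties of $D=D_0$. Let $\hat R$ be the blow-up of $R$ along $C'=\Xi\cap D'$, with exceptional divisor $E$, and let $\hat D$ and $\hat\Xi\simeq\Xi$ be the strict transforms of $D'$ and $\Xi$. Then
\[
  m\theta=\hat D+E, \qquad \hat D\cap(D_0\cup\hat\Xi)=\emptyset.
\]
The normal bundle $\hat\eta=m\eta-E$ of $\hat D$ is very ample, since $m\geq 2$.

\emph{The class $\zeta$.} By (b), we have $C_*a=\eta y$ in $H^*(D)$, where $y$ is a Gysin image from $T$. Set
\[
  \zeta=\hat\Xi_*a+D_{0*}y\in H^{2j}(\hat R).
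\]
Its restriction to $D_0$ is $C_*a-\eta y=0$, and its restriction to $\hat D$ is zero as well. The subvariety $\sigma=E\cap\hat\Xi\simeq C'$ is disjoint from $D_0$ and $\hat D$. The normal bundle of $\hat\Xi$ is $\cN(-m\theta)$, so (a) gives $\zeta|_\sigma=\delta|_{C'}\neq0$. Hence $\zeta$ is not a sum of Gysin images from $D_0$ and $\hat D$.

For small $\varepsilon>0$ the class $L=\pi^*\lambda+\theta-\varepsilon E$ is ample on $\hat R$, and it extends to an ample class on $P\cup\hat R$. Since $D_0\zeta=\hat D\zeta=0$, we have $\pi^*\eta\cdot\zeta=\theta\zeta$ and $E\zeta=m\theta\zeta$. Both terms of $\zeta$ are Gysin images from varieties lying over $T$, so $\pi^*\lambda\cdot\zeta$ is a multiple of $\pi^*\eta\cdot\zeta$. Therefore
\begin{equation} \label{eqn:Lzeta}
  L\zeta\ \text{ is a multiple of }\ \theta\zeta=\theta\cdot\hat\Xi_*a.
\end{equation}

\emph{The relation with $\delta$.} The divisor $E$ is the bundle of lines in $\cN\oplus\cO(D')$ over $C'$, and $\sigma\subseteq E$ is the zero locus of the natural map $\cO_E(E)\to\cN$. On $E$ we have $-E=\hat D-m\eta$. Thus, in $H^*(E)$,
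\[
  [\sigma]=c_c(\cN(-E))\equiv c_c(\cN(-m\eta)) \pmod{\hat D}.
\]
Using (a) and \eqref{eqn:flow}, we obtain modulo Gysin images from $\hat D$
\[
  m\theta\cdot\hat\Xi_*a=E\cdot\hat\Xi_*a=E_*([\sigma]\,a)\equiv E\cdot\pi^*\delta\equiv m\theta\cdot\pi^*\delta=m\,D_{0*}\delta.
\]
So there is a $v\in H^{2j}(\hat D)$ with
\begin{equation} \label{eqn:relation}
  \theta\zeta=D_{0*}\delta+\hat D_*v.
\end{equation}
Restricting this equation to $\hat D$ gives $\hat\eta v=0$.

\emph{Doubling.} Let $\tilde R$ be the blow-up of $\hat R$ along a smooth divisor $B\subseteq\hat D$ in $|\hat\eta|$. By Lemma~\ref{lemma:WL} we have $v|_B=0$, so \eqref{eqn:relation} remains true on $\tilde R$ by \eqref{eqn:blowup}. Subtract from $L$ a small multiple of the new exceptional divisor to make it ample. This divisor is disjoint from $D_0\cup\hat\Xi$, so $L\zeta$ does not change.

The normal bundle of $\hat D$ in $\tilde R$ is trivial. Gluing two copies of $P\cup\tilde R$ along $\hat D$ therefore gives a chain $Y$, with an ample class $L$. Let $\zeta^+$ and $\zeta^-$ be the two copies of $\zeta$, extended by zero. Since $D_{0*}\delta\sim0$ in each half, \eqref{eqn:Lzeta} and \eqref{eqn:relation} give $L\zeta^+\sim L\zeta^-$. Thus $\zeta^+-\zeta^-$ is a null class.

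Finally, on each double locus, an ample class maps $H^{n-2}$ onto $H^n$. Each double locus other than $\hat D$ has an anti-ample normal bundle, so applying $\rho$ to Gysin images from it gives all of its $H^n$. For $\hat D$, use Gysin images in $\hat R$, pulled back to $\tilde R$. Hence $\rho$ is surjective in degree $n$.
\end{proof}

\section{Null classes from isotropic cycles}
\label{s:construction}

\begin{thm} \label{thm:construction}
  Let $X$ be a smooth projective variety of dimension $d$ over $k$, with an ample class $L$. Let $x\in H^{2e}(X)$ be a nonzero primitive class such that $z=L^{d-2e}x$ is algebraic and $xz=0$. Then there is a chain over $k$ for which log hard Lefschetz fails in degree $n-1$. Moreover, the weight--monodromy conjecture fails for some projective strictly semistable log scheme over $k$.
\end{thm}

We keep these data for the whole section. Note that $z\neq0$, $Lz=0$, and $d-e\geq e\geq1$.

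\subsection{Auxiliary vector bundles}

We shall apply Proposition~\ref{prop:criterion} to a variety $C$ mapping to $X$, with $a$ a multiple of $x$. One vector bundle, $G_0$, encodes $z$. The Chern classes of $X$ enter the normal bundle of $C$, and we have no control over their products with $x$. Two further bundles will be used to cancel them.

\begin{lemma} \label{lemma:bundles}
  After replacing $x$ by a nonzero multiple, there exist vector bundles $G_0,G_1,G_2$ on $X$ and integers $0<w_1<w_2<w_3$ such that $c(G_0)=1+z$ and
  \begin{equation} \label{eqn:cancel}
    \sum_{i=1}^2\big((w_3/w_i)^l-1\big)\ch_l(G_i)=\ch_l(T_X)\qquad\text{for all } l\geq1.
  \end{equation}
\end{lemma}

\begin{proof}
Every element of $K_0(X)$ has the form $[G]-[\cO^r]$ with $G$ a vector bundle. Indeed, for a vector bundle $G'$ and $l\gg0$ there are a surjection $\cO(-l)^a\to G'$ and a subbundle inclusion $\cO(-l)^a\to\cO^r$. The sum of the kernel of the first and the cokernel of the second has class $[\cO^r]-[G']$. Also, every algebraic class has a nonzero multiple in $\ch(K_0(X))$ \cite[Example~15.2.16]{Fulton}.

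The Chern character corresponding to the total Chern class $1+tz$ has as its components fixed rational multiples of the powers of $tz$. It lies in $\ch(K_0(X))$ for sufficiently divisible $t$. This gives $G_0$.

Now choose $t\geq 1$ such that $t\ch_l(T_X)\in\ch(K_0(X))$ for each $l\geq 1$. Put $u_2=1+1/t$. Then $u_2^l-1=n_l/t^l$ with $n_l$ prime to $t$. Let $u_1\geq3$ be an integer divisible by $n_1,\dots,n_d$. For $1\leq l\leq d$ the integers $(u_1^l-1)t^l$ and $n_l$ are coprime, so there are integers $\alpha_{1,l},\alpha_{2,l}$ with
\[
  \alpha_{1,l}(u_1^l-1)+\alpha_{2,l}(u_2^l-1)=1/t.
\]
Take $G_i$ with $\ch_l(G_i)=\alpha_{i,l}\,t\ch_l(T_X)$, and choose the $w_i$ so that $w_3/w_i=u_i$ for $i=1,2$.
\end{proof}

Let $r$ be the rank of $G_0$ and put $M=r-(d-e)\geq0$. Let $X_0=X\times\PP^M$, and let $\xi$ be the hyperplane class of $\PP^M$. The bundle $\cG=G_0\boxtimes\cO(1)$ satisfies
\begin{equation} \label{eqn:euler}
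  c_r(\cG)=z\xi^M.
\end{equation}
Let $X_1\subseteq X_2$ be the projective completions of the vector bundles $G_1\subseteq G_1\oplus G_2$ over $X_0$, and embed $X_0$ in $X_1$ as the zero section. The tautological line bundle is trivial on $X_0$. We can therefore fix an embedding $X_2\subseteq\PP^\nu$ whose hyperplane class $\xi'$ restricts on $X_0$ to a linear combination of $L$ and $\xi$.

\subsection{A subvariety of a cap which maps to $X$}

\begin{prop} \label{prop:T}
  For all sufficiently large $j$, there is a cap $(P,D,\delta)$ with $\eta$ admissible and $\eta\delta=0$, together with smooth closed subvarieties $T=T_0\subseteq T_1\subseteq T_2\subsetneq D$, a morphism $T\to X_0$, and a graded $F$-subalgebra $\cR\subseteq H^*(T)$, such that:
  \begin{enumerate}[(a)]
    \item $\dim T=j+d+M$, $\cN_{T/T_1}\simeq G_1$, and $\cN_{T_1/T_2}|_T\simeq G_2$;
    \item $\cR$ contains $\eta$, $\xi$, $z$, and $\ch(\cN_{T/D}\oplus T_X)$;
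    \item the class $\omega=\delta z\xi^M\in H^{2\dim T-2e}(T)$ is nonzero, and every element of $x\cR$ of this degree is a multiple of $\omega$.
  \end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} Let $j>2\nu$. We start from Example~\ref{ex:quadric} with the quadric
\[
  Q\colon\quad \sum_{i=1}^{\nu}\det U_i+\sum_{l=0}^{j-2\nu}u_lv_l=0,
\]
where the $U_i$ are $2\times2$ matrices of coordinates. The linear sections $Q_i=\{U_i=0\}$ are smooth quadrics which meet transversally, and $\delta$ vanishes on each of them. Consider
\[
  \bar Z=\{\det U_1=\dots=\det U_\nu=0,\ v_l=0\text{ for all }l\}\subseteq Q.
\]
It has dimension $j+\nu$. Stratify it by the set $I$ of indices $i$ with $U_i=0$. Each stratum is smooth, and along it $\bar Z$ is locally the product of the stratum with the quadric cones $\{\det U_i=0\}$, $i\in I$.

Attach a cone of degree $m>\nu$, transversally to these strata and to the intersections of the $Q_i$. Then blow up the preimages of $Q_1,\dots,Q_\nu$ in turn, with exceptional divisors $E_i$. The new boundary embeds in $D'\times(\PP^3)^\nu$, the map to the $i$-th factor $\PP^3$ being given by $U_i$. Its normal bundle
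\[
  \eta=(2m-\nu)h+\sum_i(h-E_i)
\]
is therefore ample. By the local description, the strict transform $Z$ of the preimage of $\bar Z$ is smooth and irreducible. It maps to the product $(\PP^1\times\PP^1)^\nu$ of the Segre quadrics.

Let $A_0$ be the pullback to $Z$ of $\cO(1,\dots,1)$ from the product $(\PP^1)^\nu$ of the first factors. Requiring the image of each $U_i$ to lie in a given line defines a $j$-plane in $\bar Z$. The pushforward of $A_0^\nu$ to $Q$ is $m\,\nu!$ times the class of this plane, so $\int_ZA_0^\nu\delta\neq0$. Adding a large multiple of $\eta$ to $A_0$, we get a very ample line bundle $A$ on $Z$ with
\begin{equation} \label{eqn:A}
  \int_ZA^\nu\delta\neq0.
\end{equation}

\emph{Step 2.} Choose general sections $s_0,\dots,s_\nu$ of $A$. Their common zero locus $\Sigma$ is smooth of dimension $j-1$, so $\delta|_\Sigma=0$. The morphism $Z\setminus\Sigma\to\PP^\nu$ is transversal to $X_0$, $X_1$, and $X_2$. This holds in every characteristic: the sections of $A$ generate the $1$-jets at each point, and the non-transversal jets have codimension greater than $\dim Z$.

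Attach a cone of large degree, transversally to $Z$, to $\Sigma$, and to the preimages of the $X_i$ in $Z\setminus\Sigma$. On the new $Z$, the line bundle $A$ is ample and \eqref{eqn:A} still holds. Now blow up $\Sigma$, with exceptional divisor $E$. The normal bundle of the resulting cap is ample, because the cone had large degree.

The strict transform $\tilde Z$ of $Z$ is the closure in $Z\times\PP^\nu$ of the graph of $(s_0:\dots:s_\nu)$. On it we have $E=A-\xi'$, and its normal bundle is that of $Z$ twisted by $-E$. The projection $\tilde Z\to\PP^\nu$ is smooth along the exceptional divisor $\Sigma\times\PP^\nu$, so it is everywhere transversal to the $X_i$. Let $T_i\subseteq\tilde Z$ be the preimage of $X_i$. Then (a) holds.

Put $S=Z\times X_0$, so that $T\subseteq S$. Let $\cR_S\subseteq H^*(S)$ be the subalgebra generated by $H^*(Z)$, $L$, $\xi$, and $z$, and let $\cR$ be its image in $H^*(T)$. It contains $h$, the $E_i$, and $E$. In $K_0(T)$ we have
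\[
  \cN_{T/D}+T_X=\cN_{\tilde Z/D}+T_{\PP^\nu}-T_{\PP^M}.
\]
This proves (b).

The complement of $T$ in $S$ is the union of the $\binom{\nu+1}{2}$ affine open sets $\{s_it_{i'}\neq s_{i'}t_i\}$, where the $t_i$ are the coordinates of $\PP^\nu$. Their number does not depend on $j$. By Lemma~\ref{lemma:WL}, for large $j$ the Gysin map
\[
  H^{2\dim T-2e}(T)\to H^{2\dim S-2e}(S)
\]
is injective. The class of $T$ is $\sum_lA^l(\xi')^{\nu-l}\in\cR_S$, so the Gysin map sends $x\cR$ into $x\cR_S$. Since $xz=0$ and $x$ is primitive,
\[
  x\cR_S=H^*(Z\times\PP^M)\otimes\langle x,Lx,\dots,L^{d-2e}x\rangle.
\]
In degree $2\dim S-2e$, this space is spanned by the product of a point class with $z$. Since $z\xi^M\xi'=0$, the Gysin image of $\omega$ is $A^\nu\delta\cdot z\xi^M$. By \eqref{eqn:A}, it is a nonzero multiple of the same class. This proves (c).

\emph{Step 3.} The normal bundle, and the admissible class provided by \S\ref{ss:operations}, are linear combinations of $h$, the $E_i$, and $E$. All of these kill $\delta$. Apply Lemma~\ref{lemma:normalize}. It replaces the $T_i$ by finite flat covers, and properties (a)--(c) hold for these covers and the pullback of $\cR$.
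\end{proof}

\subsection{Proof of Theorem~\ref{thm:construction}}

Embed $\cG$ as a subbundle of $\cO(l\xi')^{\oplus s}$ on $X_0$, with $l\geq0$. Apply Proposition~\ref{prop:T} with $j>2e+s$. For $b\gg0$, let $C\subseteq T$ be the zero locus of a general section of $\cG(b\eta)$. It is smooth of dimension $j+e$, so its codimension in $D$ is $c=j-e$.

The variety $C$ is the common zero locus of $s$ sections of an ample line bundle on $T$. By Lemma~\ref{lemma:WL}, the restriction $H^{2e}(T)\to H^{2e}(C)$ and the Gysin map $H^{2j}(C)\to H^{2\dim T-2e}(T)$ are bijective. The class of $C$ in $T$ is $c_r(\cG(b\eta))$. It lies in $\cR$, and by \eqref{eqn:euler} it is congruent to $z\xi^M$ modulo $\eta$. This has three consequences.
\begin{enumerate}[(i)]
  \item The Gysin image of $x|_C$ in $H^*(T)$ is divisible by $\eta$, because $xz=0$.
  \item The Gysin image of $\delta|_C$ is $\omega$, because $\eta\delta=0$. Hence $\delta|_C\neq0$. By Proposition~\ref{prop:T}(c), the class $\gamma x|_C$ is a multiple of $\delta|_C$ for every $\gamma\in\cR$ of degree $2c$.
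  \item We have $\eta^cx|_C\neq0$. Indeed, $x|_T\neq0$ because $\omega\neq0$. So $x|_C\neq0$, and hard Lefschetz on $C$ applies.
\end{enumerate}
All three statements survive passage to the finite flat covers used below.

Attach a cone of large degree, so that $\eta$ becomes very ample and cuts out $C$, $T_1$, and $T_2$. This rescales $\eta$, so that $b$ becomes a rational number, and $\eta$ remains admissible. Let $w_1<w_2<w_3$ be as in Lemma~\ref{lemma:bundles}; we are free to multiply them by a common positive integer. Apply Lemma~\ref{lemma:twist} to $T_2$ with $t=w_3-w_2$, and then to $T_1$ with $t=w_2-w_1$. These steps do not change $\eta|_T$, and the resulting cap satisfies the standing hypotheses of Proposition~\ref{prop:criterion}.

Let $\cN$ be the normal bundle of $C$ in the final boundary. Let $G_3$ be the bundle $\cN_{T_2/D}|_T$ as it was before the two twists. By Lemma~\ref{lemma:twist}(a), the class $c_c(\cN(-w_1\eta))$ is the restriction to $C$ of
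\[
  \gamma=c_r\big(\cG((b-w_1)\eta)\big)\cdot\prod_{i=1}^3c_{\rm top}\big(G_i(-w_i\eta)\big).
\]
We claim that $\gamma\in\cR$. This is clear for the first factor. The remaining product is a nonzero constant times $\prod_\beta(\beta-\eta)$, where $\beta$ runs over the Chern roots of $G_i$ divided by $w_i$, for $i=1,2,3$. It is therefore a polynomial in $\eta$ and the power sums of the $\beta$. By \eqref{eqn:cancel}, for $l\geq 1$,
\[
  \frac1{l!}\sum_\beta\beta^l=\sum_{i=1}^3w_i^{-l}\ch_l(G_i)=w_3^{-l}\ch_l(G_1\oplus G_2\oplus G_3\oplus T_X).
\]
This lies in $\cR$ by Proposition~\ref{prop:T}(a) and (b), which proves the claim.

By (ii), we get $\gamma x|_C=\kappa\,\delta|_C$ for some $\kappa\in F$. If the $w_i$ are multiplied by $u$, then $\gamma$ is a polynomial in $u$ whose leading coefficient is a nonzero multiple of $\eta^c$. By (iii), we can therefore choose the $w_i$ so that $w_1\geq2$ and $\kappa\neq0$. In view of (i), Proposition~\ref{prop:criterion} applies with $m=w_1$ and $a=\kappa^{-1}x|_C$. Lemmas~\ref{lemma:null-HL} and~\ref{lemma:null-WM} finish the proof. \qed

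\section{Anisotropy and its consequences}
\label{s:converse}

In this section $k=\overline{\FF}_p$. The K\"unneth projectors of every smooth projective variety are then algebraic \cite{KatzMessing}.

\subsection{Fractional classes}

We do not assume the Lefschetz standard conjecture. To do without it, we allow denominators, in the spirit of O'Sullivan's fractional closures \cite{OSullivan}.

\begin{defin}
  A class $u\in H^{2e}(X)$ is \emph{fractional} if $u\times\beta$ is algebraic for some nonzero homogeneous algebraic class $\beta$ on some smooth projective variety.
\end{defin}

Finitely many fractional classes admit a common $\beta$. Hence fractional classes are stable under rational linear combinations, products, pullbacks, pushforwards, and composition of correspondences.

\begin{lemma} \label{lemma:cramer}
  The inverse of $L^{d-i}\colon H^i(X)\to H^{2d-i}(X)$, and the projectors of the Lefschetz decomposition, are fractional correspondences. In particular, motivated classes are fractional.
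\end{lemma}

\begin{proof}
Write this map as $f\colon V\to V'$, and let $r=\dim V$, which we may assume positive. The tensor $\beta=\bigwedge^rf$ is a nonzero algebraic class on $X^{2r}$. In the algebraic tensor ${\rm id}_V\otimes{\rm id}_{V'}\otimes f^{\otimes(r-1)}$, antisymmetrize the $r$ factors $V^\vee$ and the $r$ factors $V'$. By Cramer's rule, the result is a nonzero rational multiple of $f^{-1}\otimes\beta$. So $f^{-1}$ is fractional.

The Lefschetz projectors, and the involution $*$ used to define motivated classes, are noncommutative polynomials in $L$, the K\"unneth projectors, and these inverses.
\end{proof}

For the rest of \S\ref{s:converse}, except in \S\ref{ss:end}, we assume condition (c) of Theorem~\ref{thmi:equiv}.

\begin{prop} \label{prop:sums}
  Let $x_i\in H^{2e_i}(X_i)$ be finitely many primitive fractional classes on polarized smooth projective varieties, and let $c_i$ be positive rational numbers. If $\sum c_i\,q(x_i)=0$, then all $x_i$ are zero.
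\end{prop}

\begin{proof}
Give products of varieties the product polarization. If $x$ and $x'$ are primitive of even degree, then $x\times x'$ is primitive, and $q(x\times x')$ is a positive rational multiple of $q(x)q(x')$.

Choose $\beta$ such that all $x_i\times\beta$ are algebraic. Multiplying $\beta$ by a power of $L$, we may assume that $\beta\neq0$ and $L\beta=0$. Then $\beta$ is the image of a primitive class $\beta_0$ under the hard Lefschetz isomorphism. Replace each $x_i$ by $x_i\times\beta_0$ and adjust the $c_i$. We may now assume that $L^{\dim X_i-2e_i}x_i$ is algebraic. Taking further products with the difference of the rulings of $\PP^1\times\PP^1$, for which $q=2$, we may also assume that all $e_i$ equal the same $e>0$.

On $X=\prod_iX_i^4$, consider $x=\sum_i\sum_{l=1}^4t_{il}\,{\rm pr}_{il}^*x_i$ with $t_{il}\in\QQ$. This class is primitive, and $L^{\dim X-2e}x$ is algebraic. The cross terms in $q(x)$ vanish because $e>0$, so
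\[
  q(x)=\sum_ic_i'\Big(\sum_lt_{il}^2\Big)q(x_i)
\]
with positive rational constants $c_i'$. By the four-square theorem, we can choose the $t_{il}$ so that $q(x)=\sum c_i\,q(x_i)=0$. Condition (c) gives $x=0$, and hence $x_i=0$ for all $i$.
\end{proof}

On the primitive cohomology $P^i(X)$, consider the nondegenerate form
\[
  \phi(v,v')=(-1)^{i(i+1)/2}\int_XL^{d-i}vv'.
\]
Let $V$ be a finite orthogonal sum of such spaces, each with a positive rational multiple of $\phi$. Let $\mathcal A$ be the ring of endomorphisms of $V$ whose entries are induced by fractional correspondences. It is stable under the adjoint $u\mapsto u^\dagger$. Traces of its elements are fractional scalars, so it also contains the coefficients of their characteristic polynomials. The next statement is the analog of \cite[Theorem~3.11]{Kleiman}.

\begin{cor} \label{cor:trace}
  If $u\in\mathcal A$ and $\tr(u^\dagger u)=0$, then $u=0$. If $u\in\mathcal A$ is self-adjoint, then $V=\ker u\oplus\im u$.
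\end{cor}

\begin{proof}
A nonzero entry $P^i(X)\to P^{i'}(X')$ of $u$ has $i\equiv i'\pmod 2$. Via $\phi$, it corresponds to a primitive fractional class $y=\sum_a v_a\times v_a'$ on $X\times X'$. Its contribution to $\tr(u^\dagger u)$ is a positive rational multiple of $\sum_{a,b}\phi(v_a,v_b)\phi(v_a',v_b')$. This in turn is a positive rational multiple of $q(y)$, since
\[
  \tfrac{i(i+1)}2+\tfrac{i'(i'+1)}2+ii'\equiv\tfrac{i+i'}2\pmod2.
\]
The first assertion now follows from Proposition~\ref{prop:sums}.

For the second, write the characteristic polynomial of $u$ as $t^sg(t)$ with $g(0)\neq0$. The element $u\,g(u)\in\mathcal A$ is self-adjoint and nilpotent, so it is zero by the first assertion.
\end{proof}

\subsection{The Laplacian of the weight spectral sequence}

\begin{prop} \label{prop:converse}
  Log hard Lefschetz and the weight--monodromy conjecture hold for every projective strictly semistable log scheme $Y$ over $k$.
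\end{prop}

\begin{proof}
We follow the argument of Guill\'en and Navarro Aznar over $\CC$ \cite[\S\S 3--4]{GNA}, with Corollary~\ref{cor:trace} in place of the Hodge--Riemann relations.

Let $V=\bigoplus E_1^{a,b}$, with its differential $d=d_1$. The commuting operators $N$ and $L$ extend to an action of ${\rm SL}_2\times{\rm SL}_2$, and $V$ is the direct sum of the subspaces $N^aL^bP^i$, where $P^i$ runs over the primitive cohomology groups of the strata. Poincar\'e duality on the strata, with the signs of \emph{loc.\ cit.}, gives an invariant perfect pairing $\psi$ on $V$ for which $d$ is self-adjoint up to sign. Let $w$ be the Weyl element of ${\rm SL}_2\times{\rm SL}_2$. The subspaces $N^aL^bP^i$ are orthogonal for $\psi(-,w-)$. On each of them this form is a positive rational multiple of $\phi$, up to a sign depending only on the parity of $i$. Such a sign does not affect adjoints in $\mathcal A$. These facts use only Poincar\'e duality and hard Lefschetz on the strata. By Lemma~\ref{lemma:cramer}, we have $d\in\mathcal A$.

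The operator $d$ is a highest weight vector of weight $(1,1)$ in ${\rm End}(V)$. It generates a quotient of $U={\rm std}\boxtimes{\rm std}$, which contains $d^\dagger=\pm w^{-1}dw$. The anticommutator is an equivariant map
\[
  {\rm Sym}^2U=({\rm Sym}^2\boxtimes{\rm Sym}^2)\oplus\mathbf 1\longrightarrow{\rm End}(V).
\]
It kills the first summand, because $d^2=0$. So $\Delta=dd^\dagger+d^\dagger d=(d+d^\dagger)^2$ commutes with ${\rm SL}_2\times{\rm SL}_2$.

Apply Corollary~\ref{cor:trace} to $d+d^\dagger$. It gives $V=\ker\Delta\oplus\im\Delta$ and $\ker\Delta=\ker(d+d^\dagger)$. The space $\ker\Delta$ is graded, and $d$ and $d^\dagger$ have different degrees, so $d$ vanishes on it. The subcomplex $\im\Delta$ is acyclic, since on it $\Delta$ is both invertible and null-homotopic. Thus the $E_2$-page is isomorphic to the subrepresentation $\ker\Delta$, compatibly with $N$ and $L$. Both conjectures follow, since the spectral sequence degenerates at $E_2$.
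\end{proof}

\subsection{Proofs of the main theorems} \label{ss:end}

\begin{proof}[Proof of Theorem~\ref{thmi:equiv}]
Theorem~\ref{thm:construction} shows that each of (a) and (b) implies (c). Proposition~\ref{prop:converse} shows that (c) implies both. Lemma~\ref{lemma:cramer} and Proposition~\ref{prop:sums} show that (c) implies (d). Finally, (d) implies (c) because the classes $x$ in (c) are motivated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:conseq}]
(a) Let $x$ be a nonzero primitive algebraic class. Then $q(x)$ is a nonzero rational number. Suppose that it is negative. The class $1$ on a point has $q(1)=1$, so $q(x)+|q(x)|\,q(1)=0$. This contradicts Proposition~\ref{prop:sums}.

(b) It suffices to treat a power of Frobenius. So we may assume that $X$ is geometrically connected and defined, together with an ample class $L$, over $\FF_{p^a}$. By the Lefschetz decomposition, it is enough to consider the action of the Frobenius endomorphism $\varphi$ on $V=P^i(X)$. The characteristic polynomial of $\varphi$ on $H^i(X)$ has rational coefficients \cite{Deligne,KatzMessing}. Let $f$ be the product of its distinct irreducible factors. Then $u=f(\varphi)\in\mathcal A$ is nilpotent. Since $\varphi^\dagger=p^{ai}\varphi^{-1}$, the operators $u$ and $u^\dagger$ commute, so $\tr(u^\dagger u)=0$. By Corollary~\ref{cor:trace} we get $f(\varphi)=0$, and $f$ has no repeated roots.
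\end{proof}

\end{document}
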